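# Measure rigidity without entropy assumptions for semigroups of expanding circle maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that finitely many real-analytic expanding circle maps generate a semigroup containing a free subsemigroup of rank two. We prove that the only non-atomic stationary measure is the absolutely continuous one, and that every infinite closed invariant set is the whole circle. No entropy assumption is made. Thus the analogue of Furstenberg's ×2, ×3 conjecture holds for every analytic tuple except those conjugate to affine maps with rational coefficients. The same conclusions hold for an open dense set of $C^\infty$ tuples, and a generic pair has exactly one stationary measure.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$. An *expanding map* is a $C^\infty$ map $g:\mathbb T\to\mathbb T$ with $|g'|>1$. Fix expanding maps $g_1,\dots,g_p$, with $p\ge2$, and weights $\pi_i>0$ of sum 1. A probability measure $\nu$ is *stationary* if $\nu=\sum\pi_i(g_i)_*\nu$. A set $E$ is *invariant* if $g_iE\subset E$ for all $i$.

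There is a unique absolutely continuous stationary measure $\mu$. It is ergodic and equivalent to Lebesgue measure; see [CRV, Theorem C] and [BS, Theorem 2.11]. Carvalho, Rodrigues and Varandas [CRV] remark that measures invariant under the whole semigroup are unlikely to exist, and they ask how stationary measures relate to equilibrium states. Both issues lead to the problem of finding all stationary measures.

### Previous results

* For $x\mapsto2x$ and $x\mapsto 3x$, Furstenberg [F] proved that infinite closed invariant sets equal $\mathbb T$. His conjecture that Lebesgue measure is the only non-atomic jointly invariant measure is open. Rudolph [Ru] and Johnson [J] proved it under a positive entropy assumption. The nonlinear variants of Hochman and Shmerkin [HS] also need positive entropy.
* Einsiedler and Fish [EF] removed the entropy assumption for large, infinitely generated semigroups of integers.
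* Dayan, Ganguly and Weiss [DGW, Theorem 1] treated affine expanding maps $g_i(x)=d_ix+b_i$. If some $(1-d_i)b_j-(1-d_j)b_i$ is irrational, then Lebesgue measure is the only stationary measure.
* The classification theorems of [BFLM, BQ, BRH] need no entropy assumption. They concern invertible systems in dimension at least two.

To my knowledge, the non-atomic stationary measures had not been classified for any tuple of expanding circle maps that is not conjugate to an affine one. See [La] for the corresponding problem about closed sets.

### New results

Call the tuple *elementary* if one circle homeomorphism conjugates every $g_i$ to a map $x\mapsto d_ix+b_i$ with $b_i\in\mathbb Q$. A tuple is non-elementary exactly when its semigroup contains a free subsemigroup of rank two (Remark 3).

**Theorem A.** *Let $g_1,\dots,g_p$ be a non-elementary tuple of real-analytic expanding maps, with any positive weights. Then:*

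1. *$\mu$ is the only non-atomic stationary measure;*
2. *every closed invariant set is finite or equal to $\mathbb T$.*

**Theorem B.** *For fixed weights, both conclusions hold on an open dense subset of the space of $C^\infty$ expanding tuples.*

In particular, for these tuples a non-atomic equilibrium state in the sense of [CRV] is stationary only if it equals $\mu$.

**Corollary C.** *Let $g$ be an analytic expanding map that is not of the form $dx+b$ with $b\in\mathbb Q$. Then any non-atomic probability measure invariant under both $x\mapsto2x$ and $g$ is Lebesgue measure.*

**Corollary D.** *Let $f,g$ be any two analytic expanding maps. For all but countably many $t\in\mathbb R$, the pair $(f,g+t)$ has exactly one stationary measure. For such $t$ and every starting point, almost every random orbit equidistributes to $\mu$. The same holds for a residual set of $C^\infty$ pairs.*

**Corollary E.** *For a non-elementary tuple of expanding finite Blaschke products, every ergodic stationary measure on the circle is finitely supported or equal to $\mu$.*

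Neither hypothesis of Theorem A can simply be dropped. The conclusions fail for the elementary pair $(2x,4x)$. They also fail for any two smooth maps that agree on an invariant Cantor set of positive entropy. We do not settle Furstenberg's original conjecture, which concerns an elementary pair. Outside Corollaries D and E, we do not decide whether an atomic ergodic stationary measure can have infinitely many atoms.

### Method

The proof has three steps.

1. A jet of fixed order of the random composition, at any point, is exponentially non-concentrated (§§3–4). No separation or Diophantine hypothesis is needed.
2. A non-atomic stationary measure, even one of dimension zero, has clusters of typical points whose mutual distances have comparable logarithms. The images of a cluster determine the jet. This forces positive dimension (§5).
3. Hochman's inverse theorem [H] excludes singular measures of positive dimension (§6).

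The affine structures in Step 1 go back to Sullivan [Su], and a related construction is the dual system of [BKT]. Our condition (T) is in the spirit of Tsujii's transversality condition [Ts]. The idea of combining Taylor polynomials of bounded degree with Hochman's theorem is due to Rapaport [Ra]. The use of nearby points to generate entropy is related to [F, EF].

## 2. Preliminaries

Logarithms are in base 2. Let $W_k=\{1,\dots,p\}^k$ and $\Sigma=\{1,\dots,p\}^{\mathbb N}$, each with the Bernoulli measure $\mathbb P$. Write $\pi_w$ for the probability of a word $w$, $w|j$ for its prefix of length $j$, and $\sigma$ for the shift.

Let $T(x)=x+1$, and fix lifts $G_i:\mathbb R\to\mathbb R$ of the $g_i$. For $w\in W_k$ put $G_w=G_{w_k}\circ\dots\circ G_{w_1}$. It lifts a circle map $g_w$ of degree $d_w$, so $G_wT=T^{d_w}G_w$. Put
$$\kappa=\max_{i,x}|g_i'(x)|^{-1}<1,\qquad D=\max_{i,x}|g_i'(x)|.$$

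The nonlinearity $\eta(\phi)=\phi''/\phi'$ satisfies $\eta(\phi\circ\psi)=(\eta(\phi)\circ\psi)\psi'+\eta(\psi)$. Summing a geometric series gives $C_0$ such that $|\eta(G_w^{-1})|\le C_0$ for all $w$. With $K=e^{2C_0}$, it follows that
$$|G_w(x)-G_w(y)|\le2\ \Longrightarrow\ |G_w'(x)|\le K|G_w'(y)|. \tag{1}$$

Let $P\varphi=\sum\pi_i\,\varphi\circ g_i$ and $F(\omega,x)=(\sigma\omega,g_{\omega_1}x)$. We use the following standard facts [Ki]. A measure $\nu$ is stationary, or ergodic stationary, exactly when $\mathbb P\times\nu$ is invariant, or ergodic, for $F$. Stationary measures decompose into ergodic ones, and distinct ergodic ones are mutually singular.

Let $\mathcal D_n$ be the partition into dyadic intervals of length $2^{-n}$, and let $H$ denote Shannon entropy.

**Lemma 1.** *Let $\nu$ be ergodic stationary. Put $\lambda=\sum\pi_i\int\log|g_i'|\,d\nu$ and*
$$\alpha(\nu)=\big(h_F(\mathbb P\times\nu)-H(\pi)\big)/\lambda .$$
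*Then $-\frac1n\log\nu(\mathcal D_n(x))\to\alpha(\nu)$ for $\nu$-a.e. $x$, and $H(\nu,\mathcal D_n)=\alpha(\nu)n+o(n)$.*

*Proof.* By (1), a Bowen ball of $F$ of order $n$ and small fixed radius about $(\omega,x)$ is the product of a cylinder of length $n+O(1)$ and an interval. The interval extends to distance comparable to $|g'_{\omega|n}(x)|^{-1}$ on each side of $x$. By the Brin–Katok theorem [BK], the exponential decay rate of the measure of these balls tends almost surely to $h_F(\mathbb P\times\nu)$ as the radius tends to 0. Birkhoff's theorem then gives $\log\nu(B(x,r))/\log r\to\alpha(\nu)$ almost everywhere. Both assertions are standard consequences of this exact dimensionality. ∎

Let $\mathcal H$ be the space of continuous $h:\mathbb R\to\mathbb R$ with $h(x+1)=h(x)+1$, modulo constants. It is complete for the metric $\operatorname{osc}(h-\tilde h)$. The map $S_wh=h\circ G_w/d_w$ multiplies distances by exactly $1/|d_w|$. It depends only on $g_w$, and $S_w=S_{w_1}\circ\dots\circ S_{w_k}$.

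The fixed point $h_w$ of $S_w$ lifts the classical conjugacy from $g_w$ to an affine map, and $\mathfrak m_w=dh_w$ is the measure of maximal entropy of $g_w$. If $h_1=\dots=h_p$, this one homeomorphism conjugates all the $g_i$ to affine maps. Otherwise we call the tuple *non-affine*.

**Lemma 2.** *For a non-affine tuple:*

(a) *$\sup_g\mathbb P\{w\in W_k:g_w=g\}$ decays exponentially in $k$;*

(b) *the ratios $\max|g_w'|/\min|g_w'|$ are unbounded.*

*Proof.* Let $\mathcal B\subset\mathcal H$ be a closed ball about $\mathrm{id}$ that every $S_i$ maps into itself. It contains every $h_w$.

(a) Choose $h_i\ne h_j$, and $L$ with $S_i^L\mathcal B\cap S_j^L\mathcal B=\emptyset$. Let $a_k=\sup_h\mathbb P\{w\in W_k:S_w(\mathrm{id})=h\}$. For each $h$, one of the prefixes $i^L$, $j^L$ is impossible. Since every $S_v$ is injective, $a_{k+L}\le(1-\min_i\pi_i^L)a_k$.

(b) We use two classical facts. First, $g_w$ has a unique absolutely continuous invariant probability, whose density is the limit of the densities of $(g_w^n)_*\mathrm{Leb}$. The natural logarithm of this density is $C_0$-Lipschitz, because $|\eta(G_w^{-n})|\le C_0$. Second, the images of such densities under $g_1^n$ converge to the invariant density of $g_1$, uniformly in the initial density.

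Suppose the ratios are bounded. Then $h_w=\lim G_w^n/d_w^n$ is Lipschitz, so $\mathfrak m_w$ is the absolutely continuous invariant measure of $g_w$.

Take $g_w=g_1^n\circ g_i^n$ and let $n\to\infty$. Since $h_w\in S_i^n\mathcal B$, we have $\mathfrak m_w\to\mathfrak m_i$. On the other hand, $\mathfrak m_w$ is the image under $g_1^n$ of $(g_i^n)_*\mathfrak m_w$, which is the absolutely continuous invariant measure of $g_i^n\circ g_1^n$. Hence $\mathfrak m_w\to\mathfrak m_1$. So all $\mathfrak m_i$ coincide, a contradiction. ∎

**Remark 3.** An elementary tuple has only $O(k^p)$ distinct maps $g_w$ with $|w|\le k$, so its semigroup contains no free subsemigroup of rank two. For a non-affine tuple, the proof of (a) shows that $g_i^L,g_j^L$ generate a free semigroup.

In the remaining case we may assume that $g_1=d_1x$ and $g_2=d_2x+b$ with $b$ irrational. These maps satisfy the same relations as $y\mapsto d_1y$ and $y\mapsto d_2y+1$ on $\mathbb R$. The latter have distinct fixed points, so high powers of them generate a free semigroup.

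## 3. Jets of affine structures

### The attractor

For a diffeomorphism $\phi$ of $\mathbb R$ and a function $u$ on $\mathbb R$, put
$$\phi^*u=(u\circ\phi)\phi'+\eta(\phi),\qquad\phi_*=(\phi^{-1})^*.$$
Then $(\phi\psi)_*=\phi_*\psi_*$. For $\xi\in\Sigma$ let $\Phi_j=(G_{\xi_1}\circ\dots\circ G_{\xi_j})^{-1}$, and define
$$u_\xi=\lim_{j\to\infty}\eta(\Phi_j)=\sum_{j\ge1}\big(\eta(G_{\xi_j}^{-1})\circ\Phi_{j-1}\big)\,\Phi_{j-1}' .$$

The chain rule and induction on $r$ give $\|\Phi_j^{(r)}\|_\infty=O_r(\kappa^j)$ for $r\ge1$. So the series converges uniformly on $\mathbb R$ together with all its derivatives. The convergence is uniform in $\xi$ and locally uniform in the tuple.

Let $A_\xi$ be the uniform closure of $\{T^m_*u_\xi:m\in\mathbb Z\}$, and let $\mathcal A=\bigcup_\xi A_\xi$. These sets have the following properties.

**(A1)** *$A_\xi$ is compact and totally disconnected, and it is the closure of the $T_*$-orbit of each of its elements.* Indeed, $u_\xi$ is a uniform limit of functions with integer periods. So the isometric action of $\mathbb Z$ on $A_\xi$ extends to a continuous transitive action of the profinite completion $\widehat{\mathbb Z}$.

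**(A2)** *The map $\xi\mapsto A_\xi$ is continuous in the Hausdorff metric, so $\mathcal A$ is compact.* The elements of $\mathcal A$ are bounded by $C_0$, and are uniformly bounded in every $C^r$ norm. So uniform convergence in $\mathcal A$ implies convergence of all derivatives.

**(A3)** For a $T_*$-invariant set $A$ put $w\cdot A=\bigcup_{m\bmod d_w}(T^mG_w)_*A$. *If $w=\xi_k\dots\xi_1$, then $A_\xi=w\cdot A_{\sigma^k\xi}$.* This follows from $u_\xi=(G_w)_*u_{\sigma^k\xi}$.

**(A4)** *If the $g_i$ are analytic, so is every $u\in\mathcal A$.* The $G_i^{-1}$ extend to holomorphic contractions of a thin horizontal strip. The series converges there with a uniform bound, and Montel's theorem applies.

Let $J_N=\mathbb T\times\mathbb R^N$ be the space of jets
$$j_xu=\big(x\bmod1,\ u(x),\dots,u^{(N-1)}(x)\big).$$
The rule $g_w(j_xu)=j_{G_wx}((G_w)_*u)$ defines a smooth action on $J_N$. Each $g_w$ acts as a covering of degree $|d_w|$, by affine bijections between fibres. The set
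$$\Lambda_N=\{j_xu:x\in\mathbb R,\ u\in\mathcal A\}$$
is compact and forward invariant, and it projects onto $\mathbb T$. It depends continuously on the tuple.

### A transversality condition

**Condition (T).** *There are $N,L\ge1$ and $\beta:W_L\to(0,\infty)$ such that $\sum_{w\in W_L}\pi_w\log\beta(w)>0$ and*
$$\sum_{w\in W_L}\pi_w\,\beta(w)\,\#\big(g_w^{-1}(z)\cap\Lambda_N\big)\le1\qquad\text{for all }z\in J_N. \tag{2}$$

**Lemma 4.** *Condition (T) is $C^\infty$-open. If it holds, then (2) remains true with $\Lambda_N$ replaced by a small compact neighbourhood $U$ of $\Lambda_N$.*

*Proof.* Suppose either assertion fails. Then there are points $z_n$ violating (2), for tuples converging to the given one or for neighbourhoods shrinking to $\Lambda_N$. Along a subsequence, the counts are constant, $z_n\to z$, and the counted preimages converge to points of $g_w^{-1}(z)\cap\Lambda_N$. Distinct preimages have uniformly separated base points, so their limits are distinct. Thus $z$ violates (2). ∎

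**Proposition 5.** *Assume (T). There are $B>1$ and $c>0$ such that, for all large $k$, all $\zeta\in\Lambda_N$ and all $z\in J_N$,*
$$\mathbb P\{w\in W_k:\operatorname{dist}(g_w\zeta,z)\le B^{-k}\}\le2^{-ck}.$$

*Proof.* By conditioning on fewer than $L$ initial letters, we may assume $k=nL$. Write $w=v_1\dots v_n$ with $v_j\in W_L$. Let $\psi(w,z)$ be the number of $z'\in g_w^{-1}(z)$ such that $g_{v_1\dots v_j}z'\in U$ for all $0\le j<n$. Then
$$\psi(v_1\dots v_n,z)=\sum_{z''\in g_{v_n}^{-1}(z)\cap U}\psi(v_1\dots v_{n-1},z'').$$
Lemma 4 and induction give $\mathbb E[\beta(v_1)\cdots\beta(v_n)\psi(w,z)]\le1$. Put $2a=\mathbb E\log\beta>0$. Then
$$\mathbb P\{\psi(w,z)\ge1\}\le2^{-an}+\mathbb P\Big\{\sum_j\log\beta(v_j)<an\Big\},$$
which is exponentially small by Hoeffding's inequality.

The local inverses of the generators are uniformly Lipschitz near the compact set $\Lambda_N$. So if $B$ is large and $\operatorname{dist}(g_w\zeta,z)\le B^{-k}$, we can pull $z$ back along the orbit of $\zeta$ without leaving $U$. Hence $\psi(w,z)\ge1$. ∎

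## 4. Non-affine analytic tuples satisfy (T)

Throughout this section the tuple is non-affine.

Call an increasing $C^2$ diffeomorphism $\tau$ of $\mathbb R$ *tame* if it commutes with $T$ and $\tau_*u=\tilde u$ for some $u,\tilde u\in\mathcal A$. In that case
$$\eta(\tau)=u-(\tilde u\circ\tau)\tau'. \tag{3}$$
Integrate (3) over intervals of length at most 1, and use $\int_0^1\tau'=1$. This gives $K^{-1}\le\tau'\le K$, and then (3) gives $|\tau''|\le C_1$ for a fixed constant $C_1$. The map $T$ is tame, and inverses of tame maps are tame.

The maps $\tau_{w,r}=G_w^{-1}T^rG_w$ lift the deck transformations of $g_w$. Let $r(w)\le|d_w|$ be the least $r\ge1$ for which $\tau_{w,r}$ is tame, and put
$$\Delta(w)=|d_w|/r(w)\ge1 .$$

**Lemma 6.** $\ \sup_k\sum_{w\in W_k}\pi_w\log\Delta(w)<\infty$.

*Proof.* Fix $w\in W_k$. Put $r=r(w)$ and $\tau=\tau_{w,r}$. For $0\le j\le k$ define
$$\tau_j=G_{w|j}\,\tau\,G_{w|j}^{-1},\qquad\theta_j=|d_{w|j}|/\Delta(w).$$
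Then $\tau_j=G_s^{-1}T^rG_s$, where $s=w_{j+1}\dots w_k$ and $|d_s|=r/\theta_j$. So $\tau_j$ is increasing, commutes with $T$, and has no fixed point. Since $G_s$ is monotone, for integers $n,m\ge0$ we have
$$|\tau_j^n(y)-y|\le m\iff n\theta_j\le m. \tag{4}$$

Note that $\theta_0\le1\le\theta_k$. Let $\ell=\ell(w)$ be the largest $j$ with $\theta_j\le1$. Then
$$\Delta(w)\le D^{\ell+1},\qquad \theta_j\ge D^{-(\ell-j+1)}\quad(j\le\ell).$$
It suffices to show that $\ell(w)$ has an exponential tail, uniformly in $k$.

By (4), $|\tau_\ell-\mathrm{id}|\le1$, and so $|\tau-\mathrm{id}|\le\kappa^\ell$. Landau's inequality $\|f'\|_\infty^2\le4\|f\|_\infty\|f''\|_\infty$ gives
$$|\tau'-1|\le2\sqrt{C_1}\,\kappa^{\ell/2}.$$

Fix $\chi\in(0,1)$ with $D^\chi\kappa^{1/2}<1$. Let $(1-\chi)\ell\le j\le\ell$ and $0\le n\le2/\theta_j$. Then $n\le2D^{\chi\ell+1}$, so $(\tau^n)'\le2$ once $\ell$ exceeds a fixed $\ell_0$. By (4) and (1),
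$$(\tau_j^n)'(G_{w|j}x)=(\tau^n)'(x)\,\frac{G_{w|j}'(\tau^nx)}{G_{w|j}'(x)}\le2K.$$

Consider the 1-periodic function $\delta_j=|\tau_j-\mathrm{id}|$. Let $I$ be the interval between $y$ and $\tau_jy$. By (4), the intervals $\tau_j^nI$ with $0\le n\le1/\theta_j$ cover a full period. If $y'\in\tau_j^nI$, then the interval between $y'$ and $\tau_jy'$ lies in $\tau_j^nI\cup\tau_j^{n+1}I$. Hence, for $\ell>\ell_0$,
$$\max\delta_j\le4K\min\delta_j\qquad\text{whenever }(1-\chi)\ell\le j\le\ell. \tag{5}$$

By Lemma 2(b), fix a word $v$ with $\max|g_v'|/\min|g_v'|>16K^4$. Suppose that $v=w_{j+1}\dots w_{j'}$ with both $j$ and $j'$ in the range of (5). Then
$$\delta_{j'}(G_vy)=|G_v(\tau_jy)-G_v(y)|\le1.$$
By (1), $|G_v'(y)|$ is within a factor $K$ of $\delta_{j'}(G_vy)/\delta_j(y)$. With (5), this gives $\max|g_v'|/\min|g_v'|\le16K^4$, a contradiction.

So for $l>\ell_0$, the event $\ell(w)=l$ forces $w$ to avoid $v$ in a specified block of about $\chi l$ letters. Its probability is at most $(1-\pi_v)^{\chi l/|v|-2}$. ∎

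**Lemma 7.** *For every $u\in\mathcal A$, we have $\mathbb P\{\xi:u\in A_\xi\}=0$.*

*Proof.* Suppose this set $\Xi$ has positive probability. By (A1), $A_\xi$ is the same set $A$ for all $\xi\in\Xi$. Let $\Gamma_k=\{w\in W_k:w\cdot A=A\}$. By (A3) and mixing of the shift,
$$\mathbb P(\Gamma_k)\ge\mathbb P(\Xi\cap\sigma^{-k}\Xi)\longrightarrow\mathbb P(\Xi)^2>0. \tag{6}$$

Let $\mathcal G$ be the group of increasing $C^2$ diffeomorphisms $\phi$ that commute with $T$ and satisfy $\phi_*A=A$. By (A1), the last condition is equivalent to $\phi_*u\in A$.

The elements of $\mathcal G$ are tame. By (3), compactness of $A$ and the Arzelà–Ascoli theorem, $\mathcal G/\langle T\rangle$ is compact in the $C^2$ topology. A compact group of orientation-preserving circle homeomorphisms is conjugate to a closed group of rotations, as one sees by averaging Lebesgue measure. There are two cases.

*Case 1: $\mathcal G/\langle T\rangle$ is infinite.* Then it is conjugate to the full rotation group, so $\mathcal G\cong\mathbb R$ is connected. The orbit of $u$ under $\mathcal G$ is a connected subset of $A$, hence a point. Thus $T_*u=u$ and $A=\{u\}$.

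For $w\in\Gamma_k$ we get $(G_w)_*u=u$. So $\tau_{w,1}$ is tame, and $\Delta(w)=|d_w|\ge2^k$. By (6), this contradicts Lemma 6.

*Case 2: $\mathcal G/\langle T\rangle$ is finite.* Let $w,w'\in\Gamma_k$ have the same degree. Since $(G_w)_*u\in A=w'\cdot A$, there is $m$ such that $\phi=(T^mG_{w'})^{-1}G_w$ satisfies $\phi_*u\in A$. Equality of the degrees makes $\phi$ increasing and makes it commute with $T$. So $\phi\in\mathcal G$, and $g_w=g_{w'}\circ\phi$ on the circle.

At most $(k+1)^p$ degrees occur in $W_k$. Hence $\Gamma_k$ gives only $O(k^p)$ distinct maps $g_w$. By (6), this contradicts Lemma 2(a). ∎

**Proposition 8.** *Every non-affine analytic tuple satisfies (T).*

*Proof.* For $u\in\mathcal A$ put
$$n_w(u)=\#\{m\bmod d_w:(T^mG_w)^*u\in\mathcal A\}.$$
If $m$ and $m'$ are both counted, then $\tau_{w,m-m'}$ is tame. Hence $n_w(u)\le\Delta(w)$.

Also, $n_w(u)>0$ exactly when $u\in w\cdot\mathcal A$. Let $f_L(u)=\mathbb P\{w\in W_L:u\in w\cdot\mathcal A\}$. This function is upper semicontinuous on $\mathcal A$. By (A3), it is the probability that $\xi$ shares its first $L$ letters with some $\xi'$ for which $u\in A_{\xi'}$.

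By (A2) and Lemma 7, $f_L$ decreases pointwise to 0. Dini's theorem for upper semicontinuous functions gives $q_L:=\sup f_L\to0$. So by Lemma 6 we can fix $L$ such that $\beta(w)=1/(q_L\Delta(w))$ satisfies $\mathbb E\log\beta>0$. For this choice,
$$\sum_{w\in W_L}\pi_w\beta(w)n_w(u)\le1\qquad\text{for all }u\in\mathcal A. \tag{7}$$

It remains to pass to jets of finite order. Suppose that for every $N$ some $z_N\in J_N$ violates (2). By forward invariance of $\Lambda_N$, we have $z_N=j_{x_N}u_N$ with $x_N\in[0,1]$ and $u_N\in\mathcal A$. The preimages counted in (2) correspond to the pairs $(w,m)$, with $0\le m<|d_w|$, for which some $u_{N,w,m}\in\mathcal A$ satisfies
$$j_{x_N}\big((T^mG_w)_*u_{N,w,m}\big)=j_{x_N}u_N\quad\text{in }J_N.$$

Along a subsequence, the set of these pairs is constant, and $x_N\to x$, $u_N\to u$, $u_{N,w,m}\to u_{w,m}$. By (A2), the functions $(T^mG_w)_*u_{w,m}$ and $u$ have the same Taylor series at $x$. By (A4) they are equal. So every such pair $(w,m)$ is counted by $n_w(u)$, which contradicts (7). ∎

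## 5. Non-atomic stationary measures have positive dimension

In §§5–6 the tuple is $C^\infty$ and satisfies (T). Put
$$M=N+2,\qquad R=(2M)^3,\qquad Q=MR.$$
For an integer $t$, a *$t$-cluster* is a set of $M$ points whose mutual distances lie in $[2^{-Rt},2^{-t}]$. Let $\operatorname{cov}(E,t)$ be the least number of arcs of length $2^{-t}$ needed to cover $E$.

Taking maximal separated subsets shows the following.

$(*)$ *If $E$ contains no $t$-cluster, then its intersection with any arc of length $2^{-t}$ is covered by $2M$ arcs of length $2^{-Rt}$.*

**Lemma 9 (clusters spread).** *There are $\gamma,c_0>0$ such that the following holds for all large $t$. Let $\{x_1,\dots,x_M\}$ be a $t$-cluster, let $\gamma t/2\le k\le\gamma t$, and let $E_1,\dots,E_M\subset\mathbb T$ satisfy $\operatorname{cov}(E_a,Qt)\le2^{c_0t}$. Then*
$$\sum_{a=1}^M\mathbb P\{w\in W_k:g_wx_a\notin E_a\}>\tfrac12.$$

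*Proof.* By the chain rule, there is $B_1$ with $|G_w^{(j)}|\le B_1^k$ for $w\in W_k$ and $1\le j\le M$. We will take $\gamma$ so small that $B_1^k2^{-t}\to0$. Lift the cluster to an interval of length $2^{-t}$.

Fix arcs $I_1,\dots,I_M$ of length $2^{-Qt}$. Suppose that $g_w$ and $g_{w'}$ both send $x_a$ into $I_a$ for every $a$. Choose $m\in\mathbb Z$ such that $f=G_w-G_{w'}-m$ satisfies $|f(x_1)|\le2^{-Qt}$. The function $f$ varies by less than $1/4$ on the cluster, so $|f(x_a)|\le2^{-Qt}$ for all $a$.

For $0\le j\le M-1$, the divided difference $f[x_1,\dots,x_{j+1}]$ therefore has modulus at most $M2^{jRt-Qt}\le M2^{-t}$. It equals $f^{(j)}/j!$ at some point of the interval. Hence
$$|f^{(j)}(x_1)|=O(B_1^k2^{-t})\qquad(0\le j\le N+1).$$

Fix $\zeta\in\Lambda_N$ above $x_1$. We have $((G_w)_*u)\circ G_w=(u-\eta(G_w))/G_w'$. So the fibre coordinates of $g_w\zeta$ are fixed polynomials in the fibre coordinates of $\zeta$ and in
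$$1/G_w'(x_1),\ G_w''(x_1),\ \dots,\ G_w^{(N+1)}(x_1).$$
Since $|G_w'|,|G_{w'}'|>1$, we get $\operatorname{dist}(g_w\zeta,g_{w'}\zeta)\le B_2^k2^{-t}$, with a constant $B_2\ge B_1$ independent of $\gamma$.

Choose $\gamma$ with $(BB_2)^\gamma<2$. Then this distance is at most $B^{-k}$, and Proposition 5 gives
$$\mathbb P\{g_wx_a\in I_a\text{ for all }a\}\le2^{-c\gamma t/2}.$$
Put $c_0=c\gamma/(4M)$ and sum over the at most $2^{Mc_0t}$ choices of covering arcs. The probability that $g_wx_a\in E_a$ for all $a$ is then at most $2^{-c\gamma t/4}<1/2$. ∎

For a Borel set $E$, define
$$e_E(x)=\sup_{n\ge1}\frac1n\sum_{j<n}P^j1_{E^c}(x).$$
For stationary $\nu$, Hopf's maximal inequality says that $\nu\{e_E>a\}\le\nu(E^c)/a$.

**Lemma 10 (clusters exist).** *If $e_E(x)\le1/4$ for infinitely many $x$, then $E$ contains $t$-clusters for arbitrarily large $t$.*

*Proof.* Suppose not. By $(*)$, $\operatorname{cov}(E,Rt)\le2M\operatorname{cov}(E,t)$ for all large $t$. Since $R=(2M)^3$, this gives
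$$\operatorname{cov}(E,t)=O(t^{1/3}). \tag{8}$$

Take $x\ne y$ with $e_E(x),e_E(y)\le1/4$, at an arbitrarily small distance $\delta$. Let $n$ be maximal with $D^n\delta\le1/2$. By averaging, there is $\omega$ such that $g_{\omega|j}x$ and $g_{\omega|j}y$ both lie in $E$ for at least $n/2$ of the times $j<n$.

Up to time $n$, the distance between the two orbits grows by a factor of at least $1/\kappa$ at each step. So the distances at different times differ by at least $(\kappa^{-1}-1)\delta$.

Let $t$ be least with $2^{1-t}<(\kappa^{-1}-1)\delta$. Then $t=O(n)$. An ordered pair of arcs of length $2^{-t}$ can contain $(g_{\omega|j}x,g_{\omega|j}y)$ for at most one $j<n$. Therefore $\operatorname{cov}(E,t)^2\ge n/2$. As $\delta\to0$, this contradicts (8). ∎

**Proposition 11.** *Every non-atomic ergodic stationary measure $\nu$ has $\alpha(\nu)>0$.*

*Proof.* Suppose $\alpha(\nu)=0$. By Lemma 1 and Egorov's theorem, there is $E_0$ with $\nu(E_0^c)\le1/(64M)$ and $\operatorname{cov}(E_0,t)=2^{o(t)}$.

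Let $E=\{e_{E_0}\le1/(8M)\}$. The maximal inequality gives $\nu(E^c)\le1/8$, and then $\nu\{e_E\le1/4\}\ge1/2$. The last set is infinite because $\nu$ has no atoms. By Lemma 10, $E$ contains $t$-clusters $\{x_1,\dots,x_M\}$ with $t$ arbitrarily large. For such a cluster,
$$\sum_{k\le\gamma t}\sum_{a=1}^MP^k1_{E_0^c}(x_a)\le\frac{\gamma t+1}{8}.$$
So the inner sum is at most $1/2$ for some $k\in[\gamma t/2,\gamma t]$. This contradicts Lemma 9, applied with every $E_a=E_0$. ∎

## 6. Positive dimension excludes singularity

Let $\rho$ be a probability measure on $[0,1]$, and let $\rho_I$ be its normalized restriction to $I\in\mathcal D_i$. Given $\varepsilon$ and $m$, call $I$ *uniform* for $\rho$ if $H(\rho_I,\mathcal D_{i+m})>(1-\varepsilon)m$. Call it *atomic* if this entropy is less than $\varepsilon m$.

**Hochman's inverse theorem** [H, Theorem 2.7]. *For every $\varepsilon>0$ and $m\ge1$ there is $\delta>0$ such that the following holds for all large $n$. Let $\rho,\theta$ be probability measures on $[0,1]$ with*
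$$H(\rho*\theta,\mathcal D_n)<H(\rho,\mathcal D_n)+\delta n.$$
*Then there are disjoint $\mathcal I,\mathcal J\subset\{1,\dots,n\}$ with $|\mathcal I\cup\mathcal J|>(1-\varepsilon)n$ such that:*

* *for $i\in\mathcal I$, the cells of $\mathcal D_i$ that are uniform for $\rho$ have $\rho$-mass greater than $1-\varepsilon$;*
* *for $i\in\mathcal J$, the cells of $\mathcal D_i$ that are atomic for $\theta$ have $\theta$-mass greater than $1-\varepsilon$.*

Let $U_n(\rho)$ be the sum, over $1\le i\le n$, of the $\rho$-mass of the uniform cells of $\mathcal D_i$. For $\varepsilon\le1/2$, the theorem implies that all $\rho,\theta$ satisfy
$$H(\rho*\theta,\mathcal D_n)\ge H(\rho,\mathcal D_n)+\delta\big(H(\theta,\mathcal D_n)-2U_n(\rho)-3\varepsilon n\big)-O_{\varepsilon,m}(1). \tag{9}$$

Indeed, (9) is clear if convolution increases the entropy by at least $\delta n$. Otherwise the theorem applies, and $|\mathcal I|\le2U_n(\rho)$. In the identity
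$$H(\theta,\mathcal D_n)=\sum_{i=1}^n\tfrac1mH(\theta,\mathcal D_{i+m}\mid\mathcal D_i)+O(m),$$
every term is at most 1, and the terms with $i\in\mathcal J$ are at most $2\varepsilon$. So the bracket in (9) is at most $O(m)$. Since convolution decreases entropy by at most $O(1)$, (9) follows.

**Lemma 12.** *There is $C_2$, depending only on the tuple, with the following property. For every compact Lebesgue-null set $Z\subset\mathbb T$ there is $m$ such that, if $\varepsilon\le1/(5m)$, then*
$$U_n(\rho)\le C_2\sum_{0\le j\le C_2(s+n)}\int P^j1_{Z^c}\,d\rho_0 .$$
*Here $\rho_0$ is any probability measure on an interval of $[0,1)$, and $\rho$ is its image in $[0,1]$ under an affine map whose slope has modulus in $[1,2^s]$.*

*Proof.* Choose $m$ so that the $K2^{-m}$-neighbourhood of $Z$ has Lebesgue measure at most $1/(4KD)$. Fix $\omega\in\Sigma$.

Let $I$ be the preimage under the affine map of a cell of $\mathcal D_i$, where $1\le i\le n$. Let $j(I)$ be the largest $j$ with $|G_{\omega|j}I|\le1$. Then $j(I)\le(s+n)/\log(1/\kappa)$, and $|G_{\omega|j(I)}I|>1/D$.

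Split $I$ into $2^m$ equal pieces. By (1), their images under $G_{\omega|j(I)}$ have lengths between $2^{-m}/(KD)$ and $K2^{-m}$. These images have disjoint interiors in $\mathbb T$. So at most a quarter of them meet $Z$.

A distribution on $2^m$ points that gives mass at least $1/2$ to at most a quarter of them has entropy at most $m-(1-\frac12\log3)<m-\frac15$. So if the cell is uniform, then
$$\rho_0(I)\le2\int_I1_{Z^c}(g_{\omega|j(I)}x)\,d\rho_0(x).$$

Along a nested sequence of cells, (1) shows that $j(I)$ takes each value at most $1+\log(KD)$ times. Sum over the uniform cells and average over $\omega$. ∎

**Proposition 13.** *An ergodic stationary measure $\nu$ with $\alpha=\alpha(\nu)>0$ is not singular with respect to Lebesgue measure.*

*Proof.* Let $t\to\infty$ and $k=\lfloor\gamma t\rfloor$. Let $X\sim\nu$ and $w\in W_k$ be independent, and put $Y=g_wX$. Then $Y\sim\nu$. We represent points of $\mathbb T$ in $[0,1)$ and write $Y_r=\mathcal D_r(Y)$.

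*Step 1: the random word creates entropy.* Call $x$ *bad* if some union of at most $2^{c_0t}$ cells of $\mathcal D_{Qt}$ contains $g_wx$ with probability at least $1-1/(2M)$. By Lemma 9, the bad set contains no $t$-cluster. By $(*)$, within each cell of $\mathcal D_t$ it meets at most $4M$ cells of $\mathcal D_{Rt}$.

By Lemma 1, outside a set of measure $o(1)$ we have
$$\nu(\mathcal D_t(x))\ge2^{-2\alpha t}\quad\text{and}\quad\nu(\mathcal D_{Rt}(x))\le2^{-R\alpha t/2}.$$
So the bad set has measure at most $o(1)+4M2^{(2-R/2)\alpha t}=o(1)$.

If $x$ is not bad, the cells of $\mathcal D_{Qt}$ that contain $g_wx$ with probability less than $2^{-c_0t}$ have total probability greater than $1/(2M)$. Hence, for large $t$,
$$H(Y_{Qt}\mid X)\ge c_1t,\qquad c_1=c_0/(4M).$$

*Step 2: fixing the derivative and a window of scales.* Let $n=\lfloor c_1t/10\rfloor$. Define $b$ from $g_w'(X)$ by keeping its sign and rounding $\log|g_w'(X)|$ down to a multiple of $2^{-n}$. Then $|g_w'(X)/b-1|\le2^{-n}$, and $b$ takes $O(t2^n)$ values. Therefore
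$$H(Y_{Qt}\mid X,b,Y_{2n})\ge c_1t-3n-O(\log t)\ge c_1t/2.$$
By the chain rule for entropy, there is a deterministic $r\in[2n,Qt]$ such that
$$H(Y_{r+n}\mid\mathcal F)\ge c_2n,\qquad\text{where }\mathcal F=\sigma(X,b,Y_r),\quad c_2=c_1/(2Q). \tag{10}$$

*Step 3: a convolution.* By the ergodic theorem, there are integers $a_t=o(t)$ such that the event
$$\Omega=\{|\log|b|-\lambda k|\le a_t\}\in\mathcal F$$
has probability tending to 1. Put $s=r+\lceil\lambda k\rceil+a_t$. On $\Omega$,
$$2^{-2a_t-1}\le|b|2^{r-s}\le1. \tag{11}$$

Given $(X,w)$, sample $X'$ from $\nu$ conditioned on $\mathcal D_s(X)$. Then $X'\sim\nu$, and $X'$ is independent of $w$. So $Y'=g_wX'$ also has law $\nu$.

Since $|\eta(G_w^{-1})|\le C_0$, on $\Omega$ we have $G_wX'-G_wX=G_w'(X)(X'-X)+O(2^{-2r})$. Thus, on $\Omega$,
$$Y'=Y+b(X'-X)+O(2^{-r-n})\pmod1. \tag{12}$$

Given $\mathcal F$, the variables $Y$ and $X'$ are independent. On $\Omega$, let $\theta$ and $\rho$ be the conditional laws of $2^rY$ and $2^rb(X'-X)$, each translated into $[0,1]$. Translation changes entropies by $O(1)$. Write $\mathbb E_\Omega$ for $\mathbb E[1_\Omega\,\cdot\,]$. All entropies below are $O(t)$, so the complement of $\Omega$ contributes only $o(t)$.

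By (11) and (12), $H(Y'_r\mid\mathcal F)=o(t)$. Hence (12) and Lemma 1 give
$$\begin{aligned}\mathbb E_\Omega H(\rho*\theta,\mathcal D_n)&\le H(Y'_{r+n}\mid\mathcal F)+O(1)\\&\le H(Y'_{r+n}\mid Y'_r)+o(t)=\alpha n+o(t).\end{aligned}\tag{13}$$
By (11) and Lemma 1,
$$\mathbb E_\Omega H(\rho,\mathcal D_n)=H(\nu,\mathcal D_{s+n}\mid\mathcal D_s)+o(t)=\alpha n+o(t). \tag{14}$$
By (10),
$$\mathbb E_\Omega H(\theta,\mathcal D_n)\ge c_2n-o(t). \tag{15}$$

*Step 4: the contradiction.* Let $Z$ be compact and Lebesgue-null, and take $m,\varepsilon$ as in Lemma 12. Apply that lemma with $\rho_0$ the conditional law of $X'$. The average of $\rho_0$ is the stationary measure $\nu$, and $s=O(n)$. So for large $t$,
$$\mathbb E_\Omega U_n(\rho)\le C_3\,n\,\nu(Z^c),$$
where $C_3$ does not depend on $Z$.

Suppose $\nu$ is singular. Choose $Z$ with $C_3\nu(Z^c)\le c_2/8$. Then choose $m$, then $\varepsilon\le\min\{1/(5m),c_2/12\}$, and finally $\delta$ from (9). None of these choices depends on $t$. Taking $\mathbb E_\Omega$ in (9) and using (13)–(15), we get
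$$\alpha n+o(t)\ge\alpha n+\delta c_2n/2.$$
This is impossible, because $n$ is comparable to $t$. ∎

## 7. Proofs of the main results

**Theorem 14.** *Both conclusions of Theorem A hold for every $C^\infty$ tuple that satisfies (T).*

*Proof.* (1) By Poincaré recurrence for $F$, every atom of a stationary measure is fixed by some $g_w$ with $w$ non-empty. There are only countably many such points. So almost every ergodic component of a non-atomic stationary measure is non-atomic. By Propositions 11 and 13, such a component is not singular with respect to $\mu$. Hence it equals $\mu$.

(2) Let $E$ be infinite, closed and invariant. Then $e_E=0$ on $E$. Lemmas 10 and 9 give $\operatorname{cov}(E,Qt)>2^{c_0t}$ for infinitely many $t$.

For these $t$, let $\nu_t$ be the uniform measure on a $2^{-Qt}$-separated subset of $E$ with at least $2^{c_0t-1}$ points. Let $n$ be least with $\kappa^{n-1}<2^{-Qt}$, so that $n=O(t)$. Let $\nu$ be a weak limit point of $\frac1n\sum_{j<n}(P^*)^j\nu_t$. It is stationary and supported on $E$.

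Partition $\Sigma\times\mathbb T$ into sets $\{\omega_1=i\}\times I$, where the arcs $I$ have length less than $1/(2D)$ and $\nu$-null endpoints. For each $\omega$, the $n$-th dynamical refinement of this partition separates the atoms of $\nu_t$. So its entropy for $\mathbb P\times\nu_t$ is at least $nH(\pi)+c_0t-1$.

We have $F^j_*(\mathbb P\times\nu_t)=\mathbb P\times(P^*)^j\nu_t$. The standard averaging argument from the proof of the variational principle [W, proof of Theorem 8.6] therefore gives
$$h_F(\mathbb P\times\nu)\ge H(\pi)+\liminf\frac{c_0t}{n}>H(\pi).$$
So some ergodic component of $\nu$, supported on $E$, has $\alpha>0$. This component is non-atomic, hence equal to $\mu$. Therefore $E=\mathbb T$. ∎

**Proof of Theorem A.** For a non-affine tuple, apply Proposition 8 and Theorem 14.

Otherwise the tuple is topologically conjugate to maps $d_ix+b_i$, and a further rotation makes $b_1=0$. Since the tuple is non-elementary, some $b_j$ is irrational. By the theorem of [DGW] stated in §1, there is only one stationary measure, which must be $\mu$. Every non-empty closed invariant set carries a stationary measure, and so equals $\mathbb T$. ∎

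**Proof of Theorem B.** By Lemma 4, Proposition 8 and Theorem 14, it suffices to show that non-affine analytic tuples are dense. Analytic tuples are dense. If $h_1=h_2$, then $g_2$ is determined by $g_1$, its degree, and $g_2(0)$. So replacing $G_2(x)$ by $G_2(x)+\varepsilon\sin2\pi x$ makes the tuple non-affine. ∎

**Proof of Corollary C.** A conjugacy from $2x$ to $2x+b_1$ preserves the measure of maximal entropy, which is Lebesgue measure. So it has the form $\pm x+a$, and $a$ is rational if $b_1$ is. Hence the pair $(2x,g)$ is non-elementary.

A jointly invariant non-atomic measure is stationary, so it is absolutely continuous by Theorem A. Being invariant under $2x$, it is Lebesgue measure. ∎

**Proof of Corollary D.** Put $g_1=f$ and $g_2=g+t$. Suppose a stationary measure has an atom $z$. Poincaré recurrence for the sets $\{\omega_1=i\}\times\{z\}$ gives words $w,w'$ with $w_1=1$, $w_1'=2$ and $g_wz=g_{w'}z=z$. We show that, for each such pair of words, this happens for only countably many $t$.

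For $m\in\mathbb Z$, the equation $G_w(z)=z+m$ has a unique solution $z_{w,m}(t)$, which is analytic in $t\in\mathbb R$. Let $\ell_1(y)=d_1y$ and $\ell_2(y)=d_2y+1$, and let $y_w$ be the fixed point of the composition $\ell_w$. Since
$$G_w(z)=d_wz+t\,\ell_w(0)+O_w(1),$$
we have $z_{w,m}(t)=y_wt+O_{w,m}(1)$.

We claim that $y_w\ne y_{w'}$. Let $I$ be the convex hull of the attractor of $\{\ell_1^{-1},\ell_2^{-1}\}$. The intervals $\ell_1^{-1}I\ni y_w$ and $\ell_2^{-1}I\ni y_{w'}$ have length at most $|I|/2$, and together they contain both endpoints of $I$. So they can meet only at the midpoint of $I$. If $y_w$ were the midpoint, its orbit along $w$ would move to an endpoint of $I$ and then stay among the endpoints. This contradicts periodicity, and proves the claim.

So each function $z_{w,m}-z_{w',m'}$ is analytic and non-constant, and it has countably many zeros. For $t$ outside a countable set, no stationary measure has an atom.

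For such $t$ the pair is non-elementary, since an elementary pair has a finite invariant set. By Theorem A, $\mu$ is its only stationary measure. Breiman's law of large numbers [Br] says that, from every starting point, almost surely all limits of empirical measures are stationary. This gives equidistribution.

Finally, for fixed $w,w'$ as above, having no common fixed point is an open condition on $C^\infty$ pairs. We have just shown that it is dense. Intersecting these countably many sets with the set from Theorem B gives the residual statement. ∎

**Proof of Corollary E.** By Theorem A, it suffices to treat an ergodic stationary $\nu$ with an atom $z$. The forward orbit $O$ of $z$ has full measure. It consists of atoms, so each of its points is fixed by some $g_w$.

The orbit $O$ lies in $\mathbb P^1(\mathbb F)$, where $\mathbb F$ is the field generated by $z$ and the coefficients of the maps. Since $\mathbb F$ is finitely generated over $\mathbb Q$, [Mo] provides a height $\mathrm{ht}\ge0$ on $\mathbb P^1(\mathbb F)$ with two properties: sets of bounded height are finite, and $\mathrm{ht}(g_ix)=d_i\,\mathrm{ht}(x)+O(1)$.

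Thus $\mathrm{ht}(g_ix)\ge2\,\mathrm{ht}(x)-C$ for some $C$. A point of height greater than $C$ cannot be fixed by any $g_w$. So $O$ has bounded height, and is finite. ∎
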